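\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\Z{\mathbb Z}\def\P{\mathbb P}\def\A{\mathbb A}\def\Gm{\mathbb G_m}
\def\O{\mathcal O}\def\T{\mathfrak T}\def\m{\mathfrak m}\def\1{\mathbf 1}
\def\HZ{\mathrm H\mathbb Z}\def\MGL{\mathrm{MGL}}\def\Th{\mathrm{Th}}
\def\Spec{\mathrm{Spec}}\def\et{\mathrm{\acute et}}\def\zar{\mathrm{Zar}}
\def\ol{\overline}

\begin{document}
\title[Acyclicity of motivic complexes]{Acyclicity of motivic complexes on regular schemes and $p$-adic \'etale Tate twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral motivic cohomology of every regular local ring vanishes above the weight. It follows that Bloch's cycle complex modulo $p^r$ computes the $p$-adic \'etale Tate twists on every regular arithmetic scheme, with no condition on the reduction. Sato conjectured this for semistable schemes. The proof uses the resolution of singularities announced in December 2026.
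\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a smooth variety over a field, the motivic complex $\Z(n)$ has no cohomology sheaves in degrees greater than $n$. This is the acyclicity axiom of Beilinson and Lichtenbaum. It is what allows one to recover $\Z/p^r\Z(n)$ from roots of unity, or from logarithmic Hodge--Witt sheaves, by truncation. Its usual proof fibers the variety in smooth curves, and so does not apply to a ramified regular local ring.

In this paper we prove the axiom for all regular schemes. We then deduce Conjecture 1.4.1 of Sato \cite{Sa}, which compares Bloch's cycle complex with the $p$-adic \'etale Tate twist $\T_r(n)_X$, and we remove its semistability hypothesis.

\subsection{Vanishing result}
For a scheme $S$, let $H^{i,n}(S)$ and $\MGL^{i,n}(S)$ be the groups represented by Spitzweck's motivic cohomology spectrum $\HZ$ \cite{Sp}, \cite{BEM} and by the algebraic cobordism spectrum. We use two recent results as black boxes, both taken from the account in \cite[\S\S1--2]{CD}.
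\begin{quote}
{\bf (R) Resolution} (\cite{BK}). Every integral scheme essentially of finite type over $\Z$ receives a projective birational morphism from a regular integral scheme.

\smallskip\noindent
{\bf (HM) Integral Hopkins--Morel theorem} (\cite{BH}). The map $\MGL/(a_1,a_2,\dots)\to\HZ$ is an equivalence, where the $a_j$ are polynomial generators of the Lazard ring.
\end{quote}
The statement (R) was announced in December 2026, and we have not checked its proof. A reader who does not accept it should regard our theorems as conditional on it. The first main result is the following.

\begin{thm}\label{main}
Let $R$ be a regular local ring. Then
\[ H^{i,n}(\Spec R)=0\quad\text{and}\quad \MGL^{i,n}(\Spec R)=0\qquad\text{for all } i>n. \]
\end{thm}

\subsection{Comparison with Tate twists}\label{setting}
Let $O$ be a Dedekind ring with fraction field of characteristic zero and perfect residue fields. Let $X$ be a regular scheme, flat and of finite type over $O$. For a prime $p$, let $j:X[1/p]\to X$ be the open immersion and $\iota:Y\to X$ its reduced complement. We assume nothing about the singularities of $Y$. Following \cite{Sa}, put
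\[ \nu^{n-1}_{Y,r}:=\ker\Big(\bigoplus_{y\in Y^0}i_{y*}W_r\Omega^{n-1}_{y,\log}\to\bigoplus_{y\in Y^1}i_{y*}W_r\Omega^{n-2}_{y,\log}\Big), \]
and define $\T_r(n)_X$ by the distinguished triangle
\begin{equation}\label{tri}
\T_r(n)_X\longrightarrow\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}\overset{\sigma}\longrightarrow\iota_*\nu^{n-1}_{Y,r}[-n]\longrightarrow\T_r(n)_X[1],
\end{equation}
where $\sigma$ is given by Kato's boundary maps. Let $\Z(n)^\zar_X$ and $\Z(n)^\et_X$ be the sheafifications of Bloch's cycle complex, and let $\varepsilon:X_\et\to X_\zar$ be the change of topology. To pass from $\HZ$ to Bloch's complex we need one more input.
\begin{quote}
{\bf (P) Purity} (Chen--Ding \cite[\S\S4--7]{CD}, using (R) and a theorem of Jin away from $p$). Let $f:S\to\Spec\,\Z_{(p)}$ be flat and quasi-projective of relative dimension $m$, with $S$ regular. Then the fundamental class induces an equivalence $\HZ_S(m)[2m]\simeq f^!\HZ$.
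\end{quote}
The second main result is the following.

\begin{thm}\label{comp}
Let $n\ge0$ and $r\ge1$.
\begin{enumerate}
\item $\Z(n)_X^\zar$ is concentrated in degrees $\le n$. That is, $\mathrm{CH}^n(\O_{X,x},q)=0$ for all $x\in X$ and $q<n$.
\item There is an isomorphism $\Z(n)^\et_X\otimes^L\Z/p^r\Z\simeq\T_r(n)_X$.
\item It induces an isomorphism $\Z(n)^\zar_X\otimes^L\Z/p^r\Z\simeq\tau_{\le n}R\varepsilon_*\T_r(n)_X$.
\item The complexes in {\rm(2)} are isomorphic to the syntomic complex $\Z/p^r\Z(n)^{\mathrm{syn}}_X$ of Bhatt--Lurie \cite{BL}.
\end{enumerate}
\end{thm}

For semistable $X$, assertions (2) and (3) are the two parts of Sato's conjecture. We also obtain the integral Beilinson--Lichtenbaum conjecture, including Hilbert's theorem 90.

\begin{cor}\label{BLcor}
We have $\Z(n)^\zar_X\simeq\tau_{\le n+1}R\varepsilon_*\Z(n)^\et_X$ and $R^{n+1}\varepsilon_*\Z(n)^\et_X=0$.
\end{cor}

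\subsection{Structure of the proof}
We derive Theorem \ref{main} from two statements. The first writes a class in terms of a class on a smooth $\Z$-scheme.

\begin{thm}\label{rep}
Let $X$ be the spectrum of a regular local ring of dimension $d$, essentially of finite type over $\Z$.
\begin{enumerate}
\item $\MGL^{i,n}(X)=0$ for $i-n>d$.
\item Every $\alpha$ in the image of $\MGL^{i,n}(X)\to H^{i,n}(X)$ has the form
\begin{equation}\label{form}
\alpha=\pi_*g^*\omega,\qquad X\overset{\pi}\longleftarrow Z\overset{g}\longrightarrow T,\qquad\omega\in H^{i+2m,n+m}(T).
\end{equation}
Here $\pi$ is a projective local complete intersection morphism of virtual relative dimension $m\ge0$, and $T$ is smooth, quasi-projective and equidimensional over $\Z$.
\end{enumerate}
\end{thm}

\begin{thm}\label{van}
Let $X$ be the spectrum of a regular local ring. If $i>n$, every class of the form \eqref{form} is zero.
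\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Po}, $R$ is a filtered colimit of regular local rings essentially of finite type over $\Z$. By continuity we may assume that $R$ is such a ring. Put $X=\Spec R$, and call $i-n$ the \emph{excess} of the bidegree $(i,n)$.

By (HM), the cofiber of $\MGL\to\HZ$ is a filtered colimit of finite extensions of spectra $\Sigma^{2w+k,w}\MGL$ with $w\ge k\ge1$. Hence, if $\MGL^{*,*}(X)$ vanishes in excess $>e$, then $\MGL^{*,*}(X)\to H^{*,*}(X)$ is bijective in excess $\ge e$. By Theorems \ref{rep}(2) and \ref{van}, this map is zero in positive excess. Starting from Theorem \ref{rep}(1), descending induction on $e$ shows that both groups vanish in positive excess.
\end{proof}

\subsection{Comparison with known results}
Geisser \cite{Ge} proved Theorem \ref{comp}(1)--(3) for $X$ smooth over $O$, and Bouis and Kundu \cite{BoK} proved an analogue for smooth schemes over valuation rings. For semistable $X$, Zhong \cite{Zh} proved (2) after truncating the left side in degrees $\le n$. Bhatt and Mathew \cite{BM} described the syntomic complexes of regular schemes and identified them with $\T_r(n)_X$ in the semistable case. The point missing from these comparisons is acyclicity. One cannot hope to obtain it from a general Gersten resolution, because Gersten injectivity fails for ramified regular local rings, both modulo $p$ \cite{Fe} and integrally \cite{OAI}.

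The closest earlier result is that of Chen and Ding \cite{CD}. Also using (R), they prove the case $i=2n$ of Theorem \ref{main} and the case $q=0$ of Theorem \ref{comp}(1), which is the Claborn--Fossum conjecture. They resolve an algebraic cycle and then remove it by repeated linkage. A higher Chow cycle cannot be treated in this way, because the faces of its components cancel one another, and resolving the components destroys the cancellation. Theorem \ref{rep} overcomes this difficulty. It produces a single cycle that does not meet the faces, and then moves all the remaining information into the class $\omega$.

The induction in \S\ref{s4} is a version with supports of \cite[Theorem 3.1]{CD}; see also \cite{KV} for this use of linkage. The construction in \S\ref{s3} is modelled on the Pontryagin--Thom construction and rests on the affine representability theorem of Asok, Hoyois and Wendt \cite{AHW}.

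\subsection{Guide for the reader}
In \S\ref{s2} we show that affine representability holds over any regular base when the rank is large. We prove Theorem \ref{rep} in \S\ref{s3} and Theorem \ref{van} in \S\ref{s4}. These three sections use (R) once, in \S\ref{step3}, and do not use (P). In \S\ref{s5} we prove Theorem \ref{comp} and Corollary \ref{BLcor}.

\section*{Notation and conventions}

\subsection{}
Unadorned products are taken over $\Z$, and ``lci'' means local complete intersection. For a vector bundle $V$, we write $V^\times$ for the complement of the zero section and $\Th(V)=V/V^\times$. The zero scheme of a section $s$ is $Z(s)$. Put $\Delta^M=\Spec\,\Z[t_0,\dots,t_M]/(\sum t_j-1)$. Let $\partial\Delta^M$ be the union of its faces as a presheaf; it is $\A^1$-equivalent to the simplicial sphere $S^{M-1}$.

\subsection{}
We use the following standard properties of motivic cohomology with supports.
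\begin{enumerate}
\item[(H1)] $H^{0,0}(S)$ is the group of locally constant functions $S\to\Z$, and $H^{i,n}(S)=0$ for $n<0$ \cite[\S9]{BEM}.
\item[(H2)] Let $f:S'\to S$ be quasi-projective and lci of virtual relative dimension $m$. There is a Gysin map $f_*$ of bidegree $(-2m,-m)$, defined on classes whose support is proper over $S$. It is functorial, and satisfies the projection formula and Tor-independent base change \cite{DJK}. By (H1), $f_*1=1$ if $f$ is projective and birational, and $f_*1=\deg f$ if $f$ is finite \'etale.
\item[(H3)] A section $s$ of a bundle of rank $c$ has an Euler class $e(s)\in H^{2c,c}_{Z(s)}(S)$, the pullback of the Thom class. It is multiplicative in direct sums and additive in tensor products of line bundles. If $s$ is regular, it is the Gysin image $[Z(s)]$ of $1$.
\item[(H4)] On smooth schemes over a field or a Dedekind ring, $H^{*,*}$ is the hypercohomology of Bloch's complex \cite{Sp}, \cite{BEM}. It has a coniveau spectral sequence \cite{Le1}, and it vanishes in positive excess on the local rings of such schemes \cite[Corollary 4.4]{Ge}.
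\end{enumerate}

\section{Vector bundles of large rank}\label{s2}

Throughout this section $R$ is a regular ring of dimension $\le d$. We use the following theorem of Suslin \cite[Theorem 7.2]{Su}.
\begin{quote}
{\bf (S)} Let $C$ be a noetherian ring. Elementary matrices act transitively on the unimodular rows of length $\ge\max(3,\dim C+2)$ over $C[y_1,\dots,y_a,z_1^{\pm1},\dots,z_b^{\pm1}]$.
\end{quote}
If $C$ is regular local of dimension $\le d$, projective modules over $C[y_1,\dots,y_a]$ are stably free. By (S), those of rank $\ge d+2$ are free.

\subsection{Homotopy invariance}
The proof of the next lemma follows Lindel \cite{Li} and Roitman \cite{Ro}.

\begin{lem}\label{BQ}
Let $A$ be a smooth $R$-algebra. Every finitely generated projective $A[t]$-module $P$ of rank $\ge d+2$ is extended from $A$.
\end{lem}

\begin{proof}
By Quillen patching, we may replace $A$ by one of its local rings and $R$ by the local ring $(R,\m)$ that it dominates. We must show that $P$ is free.

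Suppose first that $A$ is a local ring of a polynomial ring $D$ over $R$. Write $P$ as the image of an idempotent matrix $\epsilon(t)$ with $\epsilon(0)$ diagonal. There is an element $c\in D$, invertible in $A$, such that $\epsilon(ct)$ has entries in $D[t]$. The image of $\epsilon(ct)$ is free by (S). Since $t\mapsto ct$ is an automorphism of $A[t]$, the module $P$ is free.

We turn to the general case. The ring $A_{\m A}$ is regular local of dimension $\le d$. By (S), $P$ becomes free over $A[1/f][t]$ for some $f\notin\m A$. We may assume that $f$ is not a unit. Choose $a_1,\dots,a_l\in A$ whose residues generate the residue field $\kappa$ of $A$ over $R/\m$. Put $A'=A[y_1,\dots,y_l]_{(\m_A,\,y-a)}$, and let $C$ be the local ring of $R[y_1,\dots,y_l]$ dominated by $A'$. Both rings have residue field $\kappa$. Since $A$ is a retract of $A'$, it suffices to show that $P$ becomes free over $A'[t]$.

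The ring $A'/\m_CA'$ is the local ring of a smooth $\kappa$-scheme at a rational point. It is faithfully flat over $A/\m A$, so $f$ is nonzero in it. Lift a regular system of parameters to $x_1,\dots,x_q\in A'$. After substitutions $x_j\mapsto x_j+x_1^{N_j}$ for $j\ge 2$, we have $f\notin(\m_C,x_2,\dots,x_q)$. Let $C'$ be the local ring of $C[x_2,\dots,x_q]$ at the origin. By Zariski's main theorem, $A'/f$ is a localization of a finite $C'$-algebra $N$, and
\[ N/\m_{C'}N=A'/(f,\m_{C'})\times N' \]
for some ring $N'$. Choose $x\in N$ with image $(x_1,1)$. Lift its image in $A'/f$ to an element $\tilde x\in A'$ with $\tilde x\equiv x_1 \bmod \m_{C'}$.

Put $B=C'[u]_{(\m_{C'},u)}$. The map $B\to A'$, $u\mapsto\tilde x$, is essentially \'etale. The finite $B$-algebra $N\otimes_{C'[u]}B$ has closed fiber $\kappa$. It is therefore a quotient of $B$ and equals $A'/f$. Let $I$ be the kernel of $B\to A'/f$. The local essentially \'etale $B/I$-algebra $A'/IA'$ has an augmentation, so it equals $B/I$. Hence $IA'=fA'$, the ideal $I$ has a single generator $h$, and $B/h=A'/h$.

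We can now patch $P\otimes_AA'$ with a free $B[1/h][t]$-module, and so descend it to a projective $B[t]$-module. This module is free by the first case.
\end{proof}

\subsection{Maps to a sphere bundle}

\begin{prop}\label{naive}
Let $S$ be a smooth affine $R$-scheme, and let $V$ be a bundle of rank $\rho\ge d+3$ on $S$ with a nowhere vanishing section. Let $S'$ be smooth and affine over $S$. Then every morphism $S'\times\partial\Delta^M\to V^\times$ in the unstable motivic homotopy category of $S$ is the restriction of a section of $V$ over $S'\times\Delta^M$ that has no zero on the faces.
\end{prop}

\begin{proof}
Put $\widetilde V=\{(v,\lambda)\in V\oplus V^\vee:\lambda(v)=1\}$, an affine bundle over $V^\times$. It is the homotopy fiber over $V$ of the map of stacks $\mathrm{Vect}_{\rho-1}\to\mathrm{Vect}_\rho$, $P\mapsto P\oplus\O$. Both stacks satisfy Nisnevich descent. By Lemma \ref{BQ}, their sets of isomorphism classes are $\A^1$-invariant on smooth affine $S$-schemes. Under these two conditions, \cite[Theorem 2.2.4]{AHW} states that the simplicial set $K=\widetilde V(S'\times\Delta^\bullet)$ computes the motivic mapping space from $S'$ to $\widetilde V$.

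By Lemma \ref{BQ} again, the bundle $\ker\lambda$ attached to a simplex of $K$ is extended from $S'$. So every simplex is the translate of a constant simplex by an element of the simplicial group $\mathrm{Aut}(V)(S'\times\Delta^\bullet)$. Thus $K$ is a disjoint union of quotients of a simplicial group by simplicial subgroups, and is a Kan complex. The given morphism is therefore represented by compatible nowhere vanishing sections on the faces of $S'\times\Delta^M$. They extend to a section over $S'\times\Delta^M$, because the simplicial abelian group $\Gamma(S'\times\Delta^\bullet,V)$ is contractible.
\end{proof}

\section{Representation of cobordism classes}\label{s3}

In this section we prove Theorem \ref{rep}. Let $X=\Spec R$ and $d$ be as in that theorem.

\subsection{Unstable representatives}\label{unst}
Let $S$ be a smooth affine $X$-scheme and $V_0$ a vector bundle on $S$. Consider a stable map
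\[ a:\1_S\longrightarrow\Sigma^{w+e,w}\Th(V_0). \]
By compactness \cite[Theorem 5.2]{Vo1}, for large $N$ it comes from a pointed unstable map $S^{N-e}\wedge\Gm^{\wedge(N-w)}\to\Th(V_0\oplus\O^N)$. Put
\[ V=V_0\oplus\O^{N+1},\qquad M=N-e+1,\qquad s=N-w+1. \]
Smash the unstable map with $\Gm$, and use the standard equivalence $\Th(V_0\oplus\O^N)\wedge\Gm\simeq V^\times$. We obtain a morphism
\[ \psi:S\times\Gm^s\times\partial\Delta^M\longrightarrow\Gm^{\wedge s}\wedge S^{M-1}\longrightarrow V^\times \]
over $S$. By Proposition \ref{naive}, for large $N$ it is the restriction of a section $F$ of $V$ over $S\times\Gm^s\times\Delta^M$ that has no zero on the faces.

\begin{proof}[Proof of Theorem \ref{rep}(1)]
Take $S=X$, $V_0=0$ and $e>d$. On the boundary, $F$ is a unimodular row of length $N+1$ over a Laurent polynomial ring whose coefficient ring has dimension $d+N-e\le N-1$. By (S), it is a row of a product of elementary matrices. These matrices lift from the boundary to the simplex, so $\psi$ factors up to homotopy through the projection to $X\times\Gm^s$. That projection is stably zero on the summand $\Gm^{\wedge s}\wedge S^{M-1}$. Hence $a=0$.

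Thus the stable cohomotopy of $X$ vanishes in excess $>d$. By the Schubert decomposition, $\MGL$ is a filtered colimit of finite extensions of spheres $\Sigma^{2j,j}\1$ with $j\ge0$. The assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{rep}(2), Step 1}\label{step1}
We write $\alpha$ in terms of an Euler class. By compactness, $\alpha$ comes from a map
\[ \1_X\longrightarrow\Sigma^{i-2k,n-k}\,q_\sharp\Th(\gamma). \]
Here $G$ is a Grassmannian over $\Z$, $\gamma$ is its tautological bundle of rank $k$, and $q:X\times G\to X$ is the projection. Put $V_0=\gamma\oplus T_G$. By duality for the smooth proper morphism $q$, we have $q_\sharp\Th(\gamma)\simeq q_*\Th(V_0)$. So our map is adjoint to a map
\[ a:\1_{X\times G}\longrightarrow\Sigma^{i-2k,n-k}\Th(V_0). \]
Let $\beta\in H^{*,*}(X\times G)$ be the pullback of the Thom class by $a$. The Gysin map of $q$ is defined by the same duality, so $\alpha=q_*\beta$.

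Let $J\to G$ be a torsor under a vector bundle with $J$ affine (Jouanolou's device). Apply \S\ref{unst} to the pullback of $a$ to $S=X\times J$. We obtain $V$, $s$, $M$ and $F$, where $V$ is defined on $G$.

The Thom class of $V$ is the boundary of a generator $\theta$ of the reduced cohomology of $V^\times$, which is a free $H^{*,*}(S)$-module of rank one. By (H1), a generator of this bidegree is unique up to sign. Hence $\psi^*\theta$ is, up to sign, the product of $\beta$ with the symbol $\{z_1,\dots,z_s\}$ of the coordinates of $\Gm^s$ and the generator of the cohomology of $S^{M-1}$. Taking the boundary, we obtain
\begin{equation}\label{euler}
e(F)=\pm\,\beta\cdot\{z_1,\dots,z_s\}\cdot\sigma_M
\end{equation}
in the cohomology of $S\times\Gm^s\times\Delta^M$ relative to the faces. Here $\sigma_M$ is the generator for $\Delta^M/\partial\Delta^M$.

\subsection{Step 2}\label{step2}
We replace the Euler class by the class of a smooth subscheme. Let $J'=J\times_GV$, which is again a torsor under a vector bundle on $G$. Put
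\[ Q=J'\times\Gm^s\times\Delta^M,\qquad Q_0=J'\times\Gm^s\times\partial\Delta^M. \]
For any scheme $S$ define
\[ \Phi_S:H^{*,*}(S\times Q,S\times Q_0)\longrightarrow H^{*,*}(S) \]
as follows. Take the coefficient of $\{z_1,\dots,z_s\}\cdot\sigma_M$, identify the cohomology of $S\times J'$ with that of $S\times G$, and apply the Gysin map to $S$. This operation is induced by a morphism of $\HZ$-modules over $\Z$, from a shifted twist of $\HZ$ to $\HZ\wedge Q/Q_0$. It therefore commutes with pullback in $S$, and with the Gysin maps of projective lci morphisms $S'\to S$. We also apply $\Phi_S$ to classes on $S\times Q$ supported on a closed subset that does not meet $S\times Q_0$.

Let $v$ be the tautological section of $V$ on $J'$. On $X\times Q$, consider the section
\[ F'=F+t_0t_1\cdots t_M\,v. \]
It agrees with $F$ on the faces, so its zero scheme $Z_0$ does not meet them. Away from the faces, $Z_0$ is the graph $v=-F/(t_0\cdots t_M)$. Hence $F'$ is a regular section, and $Z_0$ is integral and smooth over $X$, say of relative dimension $m$. The class $e(F')$ restricts to $e(F)$ at $v=0$. By homotopy invariance and \eqref{euler},
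\begin{equation}\label{PT}
\alpha=\pm\,\Phi_X([Z_0]).
\end{equation}

\subsection{Step 3}\label{step3}
We compactify $Z_0$. Let $\ol J'$ be the projective bundle over $G$ in which $J'$ is the complement of a hyperplane bundle. Put $\ol Q=\ol J'\times(\P^1)^s\times\P^M$. Let $D_1,\dots,D_l$ be the components of $\ol Q\setminus Q$ together with the closures of the faces $t_j=0$. They form a divisor with strict normal crossings relative to $\Z$.

By (R), choose a projective birational morphism from a regular integral scheme $Z$ to the closure of $Z_0$ in $X\times\ol Q$. Write $\pi:Z\to X$ and $h:Z\to\ol Q$ for the projections. Since $Z$ and $X$ are regular, $\pi$ is lci of virtual relative dimension $m$. The morphism $h^{-1}(Q)\to Z_0$ is projective and birational. In particular, $h(Z)$ does not meet $Q_0$.

\begin{lem}\label{factor}
There is a factorization $Z\overset g\to T\overset\eta\to\ol Q$ of $h$, with $T$ smooth, quasi-projective and equidimensional over $\Z$, such that $\eta(T)$ does not meet $Q_0$.
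\end{lem}

\begin{proof}
Let $E_1,\dots,E_u$ be the irreducible components of $h^{-1}(\ol Q\setminus Q)$. They are Cartier divisors, since $Z$ is regular. As $h(Z)$ does not meet $Q_0$, we have $h^*D_j=\sum_a m_{ja}E_a$ for every $j$, with $m_{ja}\ge0$.

Write $\O(E_a)$ as the pullback of $\O(1,-1)$ by a morphism from $Z$ to a product of two projective spaces over $\Z$. Let $B_a$ be the total space of $\O(1,-1)$, and $\mathcal E_a$ its zero section. The canonical section of $\O(E_a)$ defines a morphism $Z\to B_a$ under which $\mathcal E_a$ pulls back to $E_a$. Put $B=\prod_a B_a$. Let $T\to B\times\ol Q$ be the affine morphism that classifies isomorphisms
\[ \O(D_j)\simeq\O\big(\textstyle\sum_a m_{ja}\mathcal E_a\big)\qquad(1\le j\le l) \]
respecting the canonical sections. By construction, $h$ lifts to a morphism $g:Z\to T$.

Locally, $T$ is defined in $B\times\ol Q\times\Gm^l$ by equations $u_jx_j=b_j$. Here $u_j$ is a coordinate of $\Gm^l$, $x_j$ is an equation of $D_j$, and $b_j$ is a function on $B$. Since the $D_j$ have relative normal crossings, the morphism $(u_jx_j)_j$ from $\ol Q\times\Gm^l$ to $\A^l$ is smooth wherever it is defined. Hence $T$ is smooth over $B$, of constant relative dimension.

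Finally, $\eta^{-1}(D_j)$ is the union of the inverse images of those $\mathcal E_a$ with $m_{ja}>0$. Every index $a$ occurs in this way for some $D_j$ contained in $\ol Q\setminus Q$. So $\eta^{-1}(D_j)\subset\eta^{-1}(\ol Q\setminus Q)$ for all $j$, which proves the last assertion.
\end{proof}

Let $\Gamma_\eta\subset T\times Q$ and $\Gamma_h\subset Z\times Q$ be the graphs of $\eta$ and $h$, restricted over $Q$. They are closed, they are regularly embedded of the same codimension, and $\Gamma_h$ is the inverse image of $\Gamma_\eta$. By Lemma \ref{factor}, $\Gamma_\eta$ does not meet $T\times Q_0$. So we may define
\[ \omega:=\Phi_T([\Gamma_\eta])\in H^{*,*}(T). \]
Since $\Gamma_h\simeq h^{-1}(Q)$ is projective and birational over $Z_0$, property (H2) gives
\[ \pi_*g^*\omega=\pi_*\Phi_Z([\Gamma_h])=\Phi_X\big((\pi\times1)_*[\Gamma_h]\big)=\Phi_X([Z_0]). \]
By \eqref{PT}, this is $\pm\alpha$. After changing the sign of $\omega$ if necessary, we obtain Theorem \ref{rep}(2).\qed

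\section{Linkage with supports}\label{s4}

In this section we prove Theorem \ref{van}. Let $X=\Spec R$ have residue field $k$, and put $c=m+i-n$. Then $\omega$ has excess $c\ge m+1$.

We may assume that $k$ is infinite. Indeed, suppose that $k$ is finite and let $\ell$ be a prime. The union of an infinite tower of finite \'etale local extensions of $R$ of $\ell$-power degree is regular local with infinite residue field. If $\alpha$ vanishes over this union, then a power of $\ell$ kills $\alpha$, by continuity and (H2). It suffices to apply this to two primes.

We replace $T$ by its base change to the local ring $\Z'$ of $\Z$ dominated by $R$. Let $t$ be its relative dimension, and fix a projective compactification $\ol T$ over $\Z'$.

\subsection{The support of $\omega$}

\begin{lem}\label{supp}
The class $\omega$ lifts to a class with supports in a closed subset $W\subset T$ whose closure $\ol W\subset\ol T$ has closed fiber of dimension $\le t-c$.
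\end{lem}

\begin{proof}
Let $w$ be the weight of $\omega$. The cohomology of a field vanishes in positive excess. So the coniveau spectral sequence lifts $\omega$ to a class $\tilde\omega$ with supports in codimension $\ge c$. If $\Z'=\mathbb Q$, this finishes the proof.

Suppose that $\Z'=\Z_{(p)}$. The class $\tilde\omega$ has a component in $K^M_{w-c}(\kappa(z))$ at each point $z$ of codimension $c$. We make these components vanish at the points of characteristic $p$. Let $z$ be such a point, and let $\{b_1,\dots,b_{w-c}\}$ be a symbol over $\kappa(z)$. Choose regular parameters $p,x_1,\dots,x_{c-1}$ at $z$, and let $y$ be the point defined by the $x_j$.

The normalization of $\ol{\{y\}}$ has finitely many prime divisors over $p$, and exactly one lies over $z$. By weak approximation, choose $\varpi,\tilde b_j\in\kappa(y)^\times$ that are units at all the other divisors, such that at $z$ the element $\varpi$ is a uniformizer and $\tilde b_j$ lifts $b_j$. The boundary of $\{\varpi,\tilde b_1,\dots,\tilde b_{w-c}\}$ is a class with supports in codimension $\ge c$ that maps to zero in $H^{*,*}(T)$. Its only component in characteristic $p$ is $\pm\{b_1,\dots,b_{w-c}\}$ at $z$.

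After subtracting such boundaries from $\tilde\omega$, we can shrink its support to a closed set $W$ of codimension $\ge c$ that contains no point of codimension $c$ and characteristic $p$. A vertical component of $\ol W$ then has dimension $\le t-c$. A horizontal component is flat over $\Z'$, of relative dimension $\le t-c$.
\end{proof}

From now on, $\omega$ denotes such a lift.

\subsection{A residual intersection formula}

\begin{lem}\label{res}
Let $P$ be smooth over $X$, and let $U\subset P$ be a regular closed immersion of codimension $a\ge1$. Let $\rho:B\to P$ be the blow-up along $U$, and let $\epsilon$ be the equation of the exceptional divisor $E$. Let $s=(s_1,\dots,s_a)$ be sections of a line bundle $L$ that vanish on $U$, and write $\rho^*s_j=\epsilon s'_j$. Then
\[ e(s)=[U]+\rho_*e(s')\qquad\text{in } H^{2a,a}_{Z(s)}(P). \]
\end{lem}

\begin{proof}
By (H2) and (H3),
\[ e(s)=\rho_*\rho^*e(s)=\rho_*\prod_j\big(e(\epsilon)+e(s'_j)\big). \]
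One term of the product is $e(s')$. Every other term contains the factor $e(\epsilon)=[E]$. Put $x=c_1(L)$ and $\xi=c_1(\O_E(1))$. On $E$, the classes $e(\epsilon)$ and $e(s_j')$ restrict to $-\xi$ and $x+\xi$. So the sum of the other terms is the Gysin image from $E$ of
\[ \sum_{j\ge1}\binom aj(-\xi)^{j-1}(x+\xi)^{a-j}=\frac{(x+\xi)^a-x^a}{\xi}. \]
This polynomial is monic of degree $a-1$ in $\xi$. Its direct image along the $\P^{a-1}$-bundle $E\to U$ is therefore $1$.
\end{proof}

\subsection{Proof of Theorem \ref{van}}
A link of $Z$ need not map into $T$, so we allow more general schemes. Call a projective $X$-scheme $Z$ with a morphism $g:Z\to\ol T$ \emph{admissible} if $g^{-1}(\ol W)$ has an open neighborhood $U$ such that $g(U)\subset T$ and $U\to X$ is lci of virtual relative dimension $m$. The class $g^*\omega$ on $U$ is then supported on $g^{-1}(\ol W)$, which is proper over $X$. Let
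\[ I(Z)\in H^{i,n}(X) \]
be its Gysin image, which does not depend on $U$. The scheme $Z$ in \eqref{form} is admissible, and $I(Z)=\alpha$.

We prove that $I(Z)=0$ for every admissible $Z$, by induction on the dimension $b(Z)$ of the closed fiber of $g^{-1}(\ol W)$. We repeatedly use the following fact: a closed subset of a projective $X$-scheme lies in any open set that contains its closed fiber. In particular, if the closed fiber of $g^{-1}(\ol W)$ is empty, then $g^{-1}(\ol W)$ is empty and $I(Z)=0$.

\medskip\noindent
{\it Step 1. Construction of a link.}
Put $\ol P=\ol T\times_{\Z'}\P^N_X$, and let $P$ and $\ol W_P$ be the inverse images of $T$ and $\ol W$. For large $N$, embed $Z$ in $\ol P$ as a closed subscheme over $\ol T$. Then $U$ is closed in $P'=P\setminus(Z\setminus U)$, and it is regularly embedded of codimension
\[ a=t+N-m\ge1. \]
Let $\rho:\ol B\to\ol P$ be the blow-up along $Z$, and put $B=\rho^{-1}(P')$. The closed fiber of $\rho^{-1}(\ol W_P)$ is the union of two pieces.
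\begin{itemize}
\item The piece $C_1$ outside the exceptional divisor has dimension at most $t-c+N\le a-1$, by Lemma \ref{supp} and the inequality $c\ge m+1$.
\item The piece $C_2$ inside the exceptional divisor lies in $B$. It is a $\P^{a-1}$-bundle over the closed fiber of $g^{-1}(\ol W)$, so it has dimension $b(Z)+a-1$.
\end{itemize}

Choose finitely many forms of one bidegree, with coefficients in $R$, that generate the ideal sheaf of $Z$. After division by the equation of the exceptional divisor, they generate a line bundle on $\ol B$. We choose $R$-linear combinations $s_1,\dots,s_a$ of these forms one at a time, and write $s'_j$ for the resulting sections on $\ol B$. We require $s'_j$ to be nonzero at the associated points of $Z(s'_1,\dots,s'_{j-1})$, and at the generic points of the intersections of this scheme with $C_1$ and $C_2$. This is possible. Each of these finitely many points specializes to a point of the closed fiber, vanishing there is a proper linear condition on the residues of the coefficients, and $k$ is infinite.

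Put $Z'=Z(s'_1,\dots,s'_a)$. Then
\[ Z'\cap C_1=\emptyset,\qquad\dim(Z'\cap C_2)\le b(Z)-1. \]
So $Z'\cap\rho^{-1}(\ol W_P)$ lies in $B$. The scheme $Z'\cap B$ is cut out in $B$ by a regular sequence, and hence is lci of virtual relative dimension $m$ over $X$. Thus $Z'$ is admissible, and $I(Z')=0$ by induction.

\medskip\noindent
{\it Step 2. Reduction to a complete intersection.}
Let $Z(s)$ be the zero scheme of $s$ in $\ol P$. Since $Z'\cap C_1=\emptyset$, the closed fiber of $Z(s)\cap\ol W_P$ lies in $U$. Therefore
\begin{equation}\label{inside}
Z(s)\cap\ol W_P\subset P'.
\end{equation}
So the class $e(s)\cdot\omega$ on $P$ has support that is proper over $X$ and contained in $P'$. Let $J(s)\in H^{i,n}(X)$ be its Gysin image. Apply Lemma \ref{res} on $P'$, multiply by $\omega$, and push forward to $X$. By the projection formula,
\[ J(s)=I(Z)+I(Z')=I(Z). \]

\medskip\noindent
{\it Step 3. The complete intersection.}
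Let $\mathcal A$ be the affine space over $\Z'$ of all $a$-tuples of forms of the chosen bidegree. Let $\mathcal A^\circ\subset\mathcal A$ be the set of tuples with no common zero on $(\ol W\setminus W)\times\P^N$. It is open, because $\ol W\setminus W$ is proper. Over $\mathcal A^\circ$, the zero scheme of the universal tuple meets $W\times\P^N$ in a subset that is proper over $\mathcal A^\circ$. The construction of Step 2 therefore gives a class
\[ J(s^{\mathrm{univ}})\in H^{i,n}(\mathcal A^\circ). \]
By \eqref{inside}, the tuple $s$ defines a morphism $X\to\mathcal A^\circ$. By base change, $J(s)$ is the pullback of $J(s^{\mathrm{univ}})$. The morphism factors through the spectrum of a local ring of the smooth $\Z'$-scheme $\mathcal A^\circ$. There $J(s^{\mathrm{univ}})$ vanishes by (H4), because $i>n$. Hence $I(Z)=J(s)=0$.

This completes the proof of Theorem \ref{van}, and with it the proof of Theorem \ref{main}.\qed

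\section{Cycle complexes and $p$-adic \'etale Tate twists}\label{s5}

In this section we prove Theorem \ref{comp} and Corollary \ref{BLcor}. The setting is that of \S\ref{setting}. The case $n=0$ is clear, so we assume $n\ge1$.

\subsection{Acyclicity of Bloch's complex}
The conclusion of (P) also holds for smooth $\mathbb F_p$-schemes, by purity for $\Spec\,\mathbb F_p\to\Spec\,\Z$ \cite{Sp}. By transitivity, $\HZ$ satisfies purity for closed immersions of regular schemes essentially of finite type over $\Z$. Purity for arbitrary regular pairs follows. Indeed, it suffices to treat the divisor of a regular parameter in a regular local ring, and by \cite{Po} this is a filtered limit of pairs of the previous kind.

Localize $O$ at a prime, and embed an affine open subset $X'$ of $X$ in $\A^N_O$, with codimension $c$. By purity, (H4) and Levine's localization theorem \cite{Le1},
\[ H^{i,n}(X')\simeq H^{i+2c,n+c}_{X'}(\A^N_O)\simeq \mathrm{CH}^n(X',2n-i), \]
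compatibly with restriction to open subsets. So Theorem \ref{comp}(1) follows from Theorem \ref{main}.

\subsection{Identification with $\T_r(n)_X$}\label{ident}
Given acyclicity, we can argue as in \cite{Ge} and \cite{Zh}. Put $\Lambda(n)=\Z(n)\otimes^L\Z/p^r\Z$. For $U$ \'etale over $X[1/p]$, the cycle map
\begin{equation}\label{cyc}
H^i_\zar(U,\Lambda(n))\longrightarrow H^i_\et(U,\mu_{p^r}^{\otimes n})
\end{equation}
of \cite[\S12]{Le2} is bijective for $i\le n$. This follows by comparing the two coniveau spectral sequences, using Gabber's absolute purity and the norm residue theorem \cite{Vo2}. Together with Theorem \ref{comp}(1), it proves (2) and (3) over $X[1/p]$.

Now let $R$ be a local ring or a strict local ring of $X$ at a point of $Y$. By Geisser--Levine \cite{GL}, the complex $\Lambda(w)$ of a field of characteristic $p$ is $W_r\Omega^w_{\log}[-w]$. So the coniveau spectral sequence gives
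\[ H^i_Y(R,\Lambda(n))=0\quad(i\le n),\qquad H^{n+1}_Y(R,\Lambda(n))=\Gamma(R/p,\nu^{n-1}_{Y,r}) \]
in the Zariski topology. We insert this in the localization sequence, and use \eqref{cyc} and the vanishing of $H^{n+1}(R,\Lambda(n))$. We obtain isomorphisms
\begin{equation}\label{low}
H^i(R,\Lambda(n))\simeq H^i_\et(R[1/p],\mu_{p^r}^{\otimes n})\qquad(i<n)
\end{equation}
and an exact sequence
\begin{equation}\label{top}
0\to H^n(R,\Lambda(n))\to H^n_\et(R[1/p],\mu_{p^r}^{\otimes n})\to\Gamma(R/p,\nu^{n-1}_{Y,r})\to0.
\end{equation}
The last map is $\pm\sigma$, because at each generic point of $Y$ both maps are given by the tame symbol.

Take $R$ strictly local. Then \eqref{low}, \eqref{top} and acyclicity show that the cycle map $\Lambda(n)^\et\to\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}$ fits into a triangle of the form \eqref{tri}. Such a triangle is unique, by the argument of \cite[Lemma 4.2.2]{Sa}. This proves Theorem \ref{comp}(2).

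Take $R$ local. The triangle \eqref{tri} shows that $H^i_\et(R,\T_r(n))$ is the right side of \eqref{low} for $i<n$, and is the kernel of $\sigma$ in \eqref{top} for $i=n$. So $H^i(R,\Lambda(n))\to H^i_\et(R,\T_r(n))$ is bijective for $i\le n$. This proves Theorem \ref{comp}(3).

\begin{proof}[Proof of Corollary \ref{BLcor}]
Let $\mathcal C$ be the cone of $\Z(n)^\zar_X\to R\varepsilon_*\Z(n)^\et_X$. Its cohomology sheaves are torsion \cite[Proposition 3.6]{Ge}. By Theorem \ref{comp}(2) and (3), the complex $\mathcal C\otimes^L\Z/p\Z$ lies in degrees $\ge n+1$ for every prime $p$. Hence $\mathcal C$ lies in degrees $\ge n+2$. Both assertions now follow from Theorem \ref{comp}(1).
\end{proof}

\subsection{Identification with the syntomic complex}
Let $R$ be a strictly local, $p$-torsion free regular ring of residue characteristic $p$. By \cite[Theorem 1.8]{BM}, its syntomic complex is the fiber of
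\begin{equation}\label{syn}
\tau_{\le n}R\Gamma_\et(R[1/p],\mu_{p^r}^{\otimes n})\longrightarrow\big(H^n_\et(R[1/p],\mu_{p^r}^{\otimes n})/\mathrm{Sym}\big)[-n],
\end{equation}
where $\mathrm{Sym}$ is the subgroup generated by symbols of units of $R$. So Theorem \ref{comp}(4) amounts to the equality $\ker\sigma=\mathrm{Sym}$ for the strict local rings $R$ of $X$. This equality is known in the smooth case \cite[Theorem 3.4.2]{Sa}. We deduce the general case by comparing two filtrations on $K$-theory, a device also used in \cite{CD}.

The proof of \eqref{low} and \eqref{top} used only purity, acyclicity, the \'etale realization and the cohomology of fields. It therefore applies equally to the cohomology represented by $\HZ/p^r$, which has the advantage of being a functor on all rings.

By \cite{BEM}, homotopy $K$-theory has a functorial filtration $F^\bullet$ with $F^0=KH$ and $\mathrm{gr}^n=\HZ(n)[2n]$. On a noetherian ring of dimension $d$, the spectrum $F^n$ is $(n-d)$-connective. By Theorem \ref{main}, it is $n$-connective on regular local rings.

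Let $LF^n$ be the left Kan extension of $F^n$ from smooth $\Z$-algebras. Since $R$ is strictly local, $LF^n(R)$ is a colimit of values of $F^n$ on strict local rings of smooth $\Z$-schemes. Put
\[ C^n:=\mathrm{cofib}\big(LF^n(R)\to F^n(R)\big)/p^r. \]
Then $C^n$ is $n$-connective. Moreover $C^0=0$, because connective $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY} and $R$ is regular.

On strict local rings of smooth $\Z$-schemes, $\HZ(n)/p^r$ and the syntomic complex are both the fiber of \eqref{syn}. The syntomic complex is left Kan extended from smooth algebras \cite[Proposition 8.4.10]{BL}. So $\mathrm{gr}^nLF(R)/p^r$ is the fiber of \eqref{syn} for $R$, shifted by $2n$. By \eqref{low} and \eqref{top}, $\mathrm{gr}^nC$ is then concentrated in homotopical degree $n$, where it equals $\ker\sigma/\mathrm{Sym}$.

Suppose that $C^n=0$. Then $\mathrm{gr}^nC=C^{n+1}[1]$ is $(n+2)$-connective, and hence zero. So $C^{n+1}=0$. By induction, all the graded pieces vanish, and $\ker\sigma=\mathrm{Sym}$ in every weight. This completes the proof of Theorem \ref{comp}.\qed

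\begin{thebibliography}{EHKSY}
\bibitem[AHW]{AHW} A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\A^1$-homotopy theory II, Geom. Topol. 22 (2018).
\bibitem[BEM]{BEM} T. Bachmann, E. Elmanto, M. Morrow, $\A^1$-invariant motivic cohomology of schemes, arXiv:2508.09915.
\bibitem[BH]{BH} T. Bachmann, M. Hopkins, preprint (2026), Theorem 7.2, as quoted in \cite[\S2.1]{CD}.
\bibitem[BK]{BK} B. Bhatt, J. Koll\'ar, Resolutions, \texttt{math.ias.edu/\char`\~bhatt/resolutions/} (2026), as quoted in \cite[Hypothesis 1.1]{CD}.
\bibitem[BL]{BL} B. Bhatt, J. Lurie, Absolute prismatic cohomology, arXiv:2201.06120.
\bibitem[BM]{BM} B. Bhatt, A. Mathew, Syntomic complexes and $p$-adic \'etale Tate twists, Forum Math. Pi 11 (2023).
\bibitem[BoK]{BoK} T. Bouis, A. Kundu, Beilinson--Lichtenbaum phenomenon for motivic cohomology, arXiv:2506.09910.
\bibitem[CD]{CD} X. Chen, H. Ding, Comparison of Lazard ring and diagonal of algebraic cobordism, arXiv:2612.15456.
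\bibitem[DJK]{DJK} F. D\'eglise, F. Jin, A. Khan, Fundamental classes in motivic homotopy theory, J. Eur. Math. Soc. 23 (2021).
\bibitem[EHKSY]{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, Modules over algebraic cobordism, Forum Math. Pi 8 (2020).
\bibitem[Fe]{Fe} N. Feld, Finite-coefficient Gersten injectivity fails in ramified mixed characteristic, arXiv:2608.05005.
\bibitem[Ge]{Ge} T. Geisser, Motivic cohomology over Dedekind rings, Math. Z. 248 (2004).
\bibitem[GL]{GL} T. Geisser, M. Levine, The $K$-theory of fields in characteristic $p$, Invent. Math. 139 (2000).
\bibitem[KV]{KV} J. Koll\'ar, C. Voisin, Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension, Ann. of Math. 200 (2024).
\bibitem[Le1]{Le1} M. Levine, Techniques of localization in the theory of algebraic cycles, J. Algebraic Geom. 10 (2001).
\bibitem[Le2]{Le2} M. Levine, $K$-theory and motivic cohomology of schemes, preprint (1999).
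\bibitem[Li]{Li} H. Lindel, On the Bass--Quillen conjecture concerning projective modules over polynomial rings, Invent. Math. 65 (1981).
\bibitem[OAI]{OAI} OpenAI, An integral counterexample to Gersten's conjecture, preprint (2026), \texttt{github.com/openai/math}.
\bibitem[Po]{Po} D. Popescu, On a question of Swan (with an appendix by K. \v Cesnavi\v cius), Algebr. Geom. 6 (2019).
\bibitem[Ro]{Ro} M. Roitman, On projective modules over polynomial rings, J. Algebra 58 (1979).
\bibitem[Sa]{Sa} K. Sato, $p$-adic \'etale Tate twists and arithmetic duality (with an appendix by K. Hagihara), Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[Sp]{Sp} M. Spitzweck, A commutative $\P^1$-spectrum representing motivic cohomology over Dedekind domains, M\'em. Soc. Math. Fr. 157 (2018).
\bibitem[Su]{Su} A. Suslin, On the structure of the special linear group over polynomial rings, Math. USSR Izv. 11 (1977).
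\bibitem[Vo1]{Vo1} V. Voevodsky, $\A^1$-homotopy theory, Proc. ICM Berlin, vol. I (1998).
\bibitem[Vo2]{Vo2} V. Voevodsky, On motivic cohomology with $\Z/l$-coefficients, Ann. of Math. 174 (2011).
\bibitem[Zh]{Zh} C. Zhong, Comparison of dualizing complexes, J. reine angew. Math. 695 (2014).
\end{thebibliography}
\end{document}
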